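\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title[Fibonacci bounds for regularity]{Fibonacci bounds for Castelnuovo-Mumford regularity and sharp bounds for initial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Castelnuovo-Mumford regularity, arithmetic degree, initial ideal, Gr\"obner basis.}
\subjclass[2020]{13D02, 13D45, 13P10}

\begin{abstract}
A homogeneous ideal generated in degrees at most $\Delta$ in $n\ge4$ variables has regularity at most $2\Delta^{F_{n-1}}$, where $F_k$ is the $k$-th Fibonacci number. Over a perfect field, a radical ideal of dimension $d\ge3$ and arithmetic degree $a$ has regularity at most $(3a)^{F_d}$. Thus the base $2$ of the known doubly exponential bounds can be lowered to the golden ratio. For initial ideals it cannot: we find their largest regularity asymptotically, with the leading constant, both in terms of $\Delta$ and in terms of $a$.
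\end{abstract}
\maketitle

\section*{Introduction}

Since the work of Hermann [He], the general degree bounds for polynomial ideals have been squared by each additional variable. Let $I\ne0$ be a proper homogeneous ideal of $R=K[x_1,\dots,x_n]$, and put $S=R/I$, $d=\dim S$, $c=n-d$. Let $\Delta=\delta_1\ge\delta_2\ge\cdots$ be the degrees of the minimal generators of $I$. We assume $\Delta\ge2$ and write
$$\pi=\delta_1\cdots\delta_c,\qquad \sigma=\delta_1+\cdots+\delta_c-c.$$
Galligo and Giusti in characteristic zero, and Caviglia and Sbarra in general, proved that $\reg I\le(2\Delta)^{2^{n-2}}$ (see [BM], [CS]). Hoa [H, Theorem 2.1] obtained $\reg I\le(\pi+\Delta-1)^{2^{d-1}}$ for $d\ge1$. There are further refinements in [CF], [CFN] and [CD]; for instance, $\reg I\le\Delta^{2^{n-2}}$ for $n\ge3$ by [CD, Corollary 2.13]. In all of them the exponent doubles with the dimension. Our first result replaces the doubling by the Fibonacci recursion $F_0=0$, $F_1=1$, $F_{k+2}=F_{k+1}+F_k$.

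\begin{Theorem}\label{I1} Let $K$ be any field.
\begin{itemize}
\item[(i)] If $n\ge4$, then $\reg I\le2\Delta^{F_{n-1}}$.
\item[(ii)] If $d=2$, then $\reg I\le\pi+\sigma+\Delta-1$. If $d\ge3$, then $\reg I\le2\pi^{F_{d-1}}\Delta^{F_{d-2}}$.
\end{itemize}
\end{Theorem}

The exponents are optimal for $n=4,5$ and for $d=2$ (Example \ref{B2}). We have not determined the optimal exponent in general. Yap's refinement [Y] of the Mayr-Meyer construction [MM] gives a lower bound of about $2^{n/2}$ for it, which we raise to about $3^{n/3}$ (Proposition \ref{B3}). So its rate of growth lies between $1.442\ldots$ and $1.618\ldots$.

Suppose now that $S$ is reduced, of degree $e$. Its arithmetic degree $a=\adeg I$ is the sum of the degrees of all minimal primes of $I$. One of the main results of [H] is the bound $\reg I\le(\binom e2+a)^{2^{d-2}}$ for $d\ge2$, which has order $a^{2^{d-1}}$ when $e=a$. No polynomial in $a$ can serve for all $d$, even for prime ideals [MP]. Here too the exponent can be reduced by an exponential factor.

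\begin{Theorem}\label{I2} Let $K$ be perfect and $S$ reduced of dimension $d\ge3$. Then
$$\reg I\le(3\adeg I)^{F_d}.$$
\end{Theorem}

For $d=3,4,5,6$ the exponents $4,8,16,32$ become $2,3,5,8$. Unlike the bound of [H], this one is not proved for imperfect fields.

The other main bound of [H] concerns initial ideals, for arbitrary term orders and coordinates. It states that $\reg(\ini I)\le(\frac32\Delta^c+\Delta)^{d2^{d-1}}$, and that $\reg(\ini I)\le a^{(n-1)2^{d-1}}$ if $S$ is reduced. The next two theorems give the asymptotically exact form of both inequalities.

\begin{Theorem}\label{I3} Let $K$ be any field and $d\ge1$. For every term order and all coordinates:
\begin{itemize}
\item[(i)] $\reg(\ini I)<2\left(\frac{\pi+\sigma+\Delta}2\right)^{2^{d-1}}$.
\item[(ii)] If $S$ is reduced, then $\reg(\ini I)<2\left(\frac{\adeg I+1}2\right)^{2^{d-1}}$.
\end{itemize}
\end{Theorem}

Part (i) is close to a result of Mayr and Ritscher [MR]. Refining the work of Dub\'e [D], they bounded the degrees in reduced Gr\"obner bases by the slightly smaller number $2(\frac{\pi+\Delta}2)^{2^{d-1}}$. The new points are (ii) and the matching lower bounds.

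\begin{Theorem}\label{I4} Let $K$ be infinite, $c\ge2$, $d\ge1$, $n=c+d$ and $q=2^{d-1}$.
\begin{itemize}
\item[(i)] For all $\delta_1,\dots,\delta_c\ge q$ there is a reduced complete intersection of these degrees whose lexicographic initial ideal has a minimal generator of degree at least $2^{1-q}\prod_{i=1}^c\frac{\delta_i!}{(\delta_i-q)!}$.
\item[(ii)] For every $a\ge q$ there is an intersection of $a$ linear primes of height $c$ whose lexicographic initial ideal has a minimal generator of degree at least $2^{1-q}\frac{a!}{(a-q)!}$.
\end{itemize}
\end{Theorem}

Hence, for $K$ infinite and fixed $c\ge2$, $d\ge1$, the largest value of $\reg(\ini I)$ is
$$(2+o(1))\,(\Delta^c/2)^{2^{d-1}}\quad(\Delta\to\infty),$$
and for reduced rings of arithmetic degree $a$ it is
$$(2+o(1))\,(a/2)^{2^{d-1}}\quad(a\to\infty).$$
The same holds for the largest degree in a reduced Gr\"obner basis. For $c=2$ the order of growth is $\Delta^{2^{n-2}}$, whereas the best earlier lower bound known to us is that of [Y]. By contrast, Theorem \ref{I1} and [BS] give degrees at most $2\Delta^{F_{n-1}}$ for the reverse lexicographic order in generic coordinates. Theorem \ref{I4} carries to all dimensions a phenomenon found for space curves by Conca and Sidman [CoS], and for surfaces in $\PP^4$ by Ahn, Kwak and Song [AKS].

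The idea behind Theorem \ref{I1} is the following. As in Hermann's method, we cut $S$ by forms $f_1,f_2,\dots$, each of which kills the torsion left by its predecessors. The usual choice of $f_{k+1}$ is a minor of a presentation of $S/(f_1,\dots,f_k)S$ over a Noether normalization. We observe that these minors, once their common factor is removed, already supply $f_{k+2}$. This delay of one step produces the Fibonacci numbers.

The forms $f_k$ are constructed in Section \ref{A}. Theorem \ref{I1} and the lower bounds for $\reg I$ are proved in Section \ref{B}, and Theorem \ref{I2} in Section \ref{C}. Sections \ref{D} and \ref{E} contain the proofs of Theorems \ref{I3} and \ref{I4}.

\section{Annihilators of small degree}\label{A}

Let $\mm=(x_1,\dots,x_n)$. In this section $K$ is algebraically closed and $I$ is generated by forms $h_1,\dots,h_r$ of degrees at most $\Delta$. Given a regular sequence of forms $f_1,\dots,f_k$ in $R$, set $S_i=R/(I,f_1,\dots,f_i)$, and let $T_i$ be the largest submodule of $S_i$ of dimension less than $n-i$. We call the sequence {\it admissible} if
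$$f_{i+1}T_i=0\quad\text{for }0\le i<k.$$
A regular sequence contained in $I$ is admissible.

\begin{Lemma}\label{A1} Let $f_1,\dots,f_k$ be admissible. Then $f_{i+1}$ is a nonzerodivisor on $S_i/T_i$ for $i<k$, and $H^0_\mm(S)\to S_k$ is injective.
\end{Lemma}

\begin{proof} The associated primes of $S_i/T_i$ are minimal primes of $(f_1,\dots,f_i)$, which gives the first claim. So $f_{i+1}u\in T_i$ implies $u\in T_i$, and then $f_{i+1}u=0$. Hence $T_i$ embeds in $S_{i+1}$, and so does its submodule $H^0_\mm(S_i)$.
\end{proof}

Let $A$ be a polynomial ring over $K$, and $\psi$ a matrix of rank $\rho$ over $A$. Write the ideal of $\rho$-minors as $I_\rho(\psi)=h\,\fa(\psi)$, where $h$ is the greatest common divisor of these minors. No prime of height one contains $\fa(\psi)$. The next proof uses an elementary case of the factorization of minors in [BE].

\begin{Lemma}\label{A2} Let $M=\operatorname{coker}\psi$, with torsion submodule $T$. Let $f$ be an endomorphism of $M$ which kills $T$ and is injective on $M/T$. Then $\fa(\psi)$ kills every element of $M/fM$ that vanishes at all primes of height one.
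\end{Lemma}

\begin{proof} Below, $P$ runs over the primes of height one. For a finite torsion-free module $Y$ put $\widetilde Y=\bigcap_PY_P$. If $pY\subseteq Y'\subseteq Y$ with $p\in A$ and $Y'$ free, then $p\widetilde Y\subseteq\widetilde{Y'}=Y'\subseteq Y$.

The matrix of $\rho$-minors of $\psi$ has rank one. Since $A$ is factorial, the minor with row set $U$ and column set $V$ is therefore $hp_Up'_V$ with $p_U,p'_V\in A$. The products $p_Up'_V$ generate $\fa(\psi)$. Fix a nonzero one, and let $N=\operatorname{im}\psi$. By Cramer's rule for columns, $p'_VN$ lies in the free module spanned by the columns in $V$. By Cramer's rule for rows, $p_U(M/T)$ lies in the free module spanned by the generators with index outside $U$. Thus
$$p'_V\widetilde N\subseteq N,\qquad p_U\widetilde{M/T}\subseteq M/T.$$

Let $v\in M$ satisfy $v=f(w_P)$ with $w_P\in M_P$ for every $P$. As $f$ is injective on $M\otimes\Frac A$, all $w_P$ have the same image $\bar w$ there, and $\bar w\in\widetilde{M/T}$. Choose $w\in M$ with image $p_U\bar w$. Then $p_Uw_P-w\in T_P$, so $z=p_Uv-f(w)$ vanishes in every $M_P$. A lift of $z$ to the target of $\psi$ lies in $\widetilde N$. Hence $p'_Vz=0$, that is, $p_Up'_Vv\in fM$.
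\end{proof}

Our matrices will have entries of large degree, and a direct estimate of their minors would be too weak. We avoid it by turning the $f_i$ into powers of variables. The next lemma is the linearization of forms due to Childs [C] and Backelin and Herzog [BH]. Commuting forms with noncommutative coefficients also appear in the recent work [O] on the Eisenbud-Green-Harris conjecture, whose results we do not use.

\begin{Lemma}\label{A3} Let $f_1,\dots,f_k$ be forms of positive degrees $g_1,\dots,g_k$. There are commuting square matrices $L_1,\dots,L_k$ of linear forms such that $L_i^{g_i}=f_i\cdot1$.
\end{Lemma}

\begin{proof} By placing the matrices in different factors of a tensor product, we reduce to one form, of degree $g$. Let $\zeta\in K$ be a root of the $g$-th cyclotomic polynomial. For linear forms $\ell_1,\dots,\ell_g$ define $Ze_i=\ell_ie_{i+1}$ and $De_i=\zeta^ie_i$, with indices modulo $g$. Then $Z^g=\ell_1\cdots\ell_g$, $D^g=1$ and $DZ=\zeta ZD$. The Gaussian binomial coefficients $\binom gi_\zeta$ vanish for $0<i<g$. So $L^g=f$ implies
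$$(Z\otimes1+D\otimes L)^g=\ell_1\cdots\ell_g+f.$$
Now use induction on the number of terms of the form.
\end{proof}

\begin{Lemma}\label{A4} Let $f_1,\dots,f_k$ be a regular sequence of forms of degrees $g_1,\dots,g_k$, and $B=R/(f_1,\dots,f_k)$. Choose coordinates so that $B$ is finite, hence free, over $A=K[x_{k+1},\dots,x_n]$. Let $\psi$ be the $A$-linear map $(h_1,\dots,h_r):B^r\to B$. Then the forms of degree at most $\Delta g_1\cdots g_k$ in $\fa(\psi)$ generate an ideal $\fa'$ that lies in no prime of height one.
\end{Lemma}

\begin{proof} Take matrices $L_i$ as in Lemma \ref{A3}, of size $m$. Make $E=R^m$ a graded module over the polynomial ring $A[y_1,\dots,y_k]$ by letting $y_i$ act as $L_i$. The sequence $y_1^{g_1},\dots,y_k^{g_k},x_{k+1},\dots,x_n$ acts as $f_1,\dots,f_k,x_{k+1},\dots,x_n$. So it is $E$-regular, with quotient of finite length. Hence $E$ is finite and free over $A[y]$. Its Hilbert series is $m/(1-z)^n$, so it has a basis $e_1,\dots,e_m$ in degree zero.

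Multiplication by $h_j$ commutes with the $L_i$. It is therefore given by a matrix of forms of degree $\deg h_j$ in $A[y]$. The $A$-module $B^m=E/(y_1^{g_1},\dots,y_k^{g_k})E$ has the basis $y^\alpha e_l$ with $\alpha_i<g_i$. In this basis all entries of $\psi^{\oplus m}$ are forms of degree at most $\Delta$. If $\rho$ is the rank of $\psi$, it follows that
$$h^m\fa(\psi)^m=I_\rho(\psi)^m=I_{m\rho}(\psi^{\oplus m})$$
is generated in degrees at most $m\rho\Delta$. The same is then true of $\fa(\psi)^m$.

In a product of $m$ forms with total degree at most $m\rho\Delta$, some factor has degree at most $\rho\Delta$. Since $\rho\le g_1\cdots g_k$, we obtain $\fa(\psi)^m\subseteq\fa'$.
\end{proof}

\begin{Proposition}\label{A5} Let $0\le k\le n-2$. An admissible sequence $f_1,\dots,f_{k+1}$ of degrees $g_1,\dots,g_{k+1}$ extends to an admissible sequence $f_1,\dots,f_{k+2}$ with
$$\deg f_{k+2}=\Delta g_1\cdots g_k.$$
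\end{Proposition}

\begin{proof} Apply Lemma \ref{A4} to $f_1,\dots,f_k$. The cokernel of $\psi$ is $S_k$, and its $A$-torsion is $T_k$. By Lemma \ref{A1}, multiplication by $f_{k+1}$ satisfies the assumptions of Lemma \ref{A2}. As $\dim T_{k+1}\le\dim A-2$, we get $\fa'T_{k+1}=0$.

A minimal prime of $(f_1,\dots,f_{k+1})$ contracts to a prime of height one in $A$. This prime contains neither $\fa'$ nor the homogeneous maximal ideal of $A$. So it does not contain the component of $\fa'$ of degree $\Delta g_1\cdots g_k$. A general element of that component can be taken as $f_{k+2}$.
\end{proof}

\section{Bounds in terms of the defining degrees}\label{B}

We deduce Theorem \ref{I1} from a more precise statement.

\begin{Theorem}\label{B1} Let $I$ be generated in degrees at most $\Delta$ and contain a regular sequence of forms of degrees $g_1,\dots,g_s$, where $s\ge1$. Put $g_k=\Delta g_1\cdots g_{k-2}$ for $k>s$. Then
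$$\reg I\le\Delta+\sum_{k=1}^{n-1}(g_k-1).$$
\end{Theorem}

\begin{proof} We may assume that $K$ is algebraically closed. Denote the sum by $\Sigma$, and use induction on $n$. The case $n=1$ is clear.

Let $n\ge2$. Proposition \ref{A5} gives an admissible sequence $f_1,\dots,f_{n-1}$ of degrees $g_1,\dots,g_{n-1}$. For a general linear form $x$, the ring $B=R/(f_1,\dots,f_{n-1})$ is free over $K[x]$, with a basis in degrees at most $\Sigma$. So the $K[x]$-module $S_{n-1}=B/IB$ has its relations in degrees at most $\Sigma+\Delta$. Its torsion therefore lies in degrees at most $\Sigma+\Delta-1$, and by Lemma \ref{A1} so does $H^0_\mm(S)$.

For $i\ge1$ we have $H^i_\mm(S)_t=0$ when $t+i>\reg S/xS$. The first $\min\{s,n-1\}$ forms of the given sequence remain a regular sequence modulo $x$. Hence $\reg S/xS\le\Sigma+\Delta-1$ by induction, and $\reg S\le\Sigma+\Delta-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I1}] (ii) By Krull's theorem, deleting the first $i-1$ generators of $I$ leaves an ideal of height at least $c-i+1$. So, after a field extension, $I$ contains a regular sequence of degrees $\delta_c,\dots,\delta_1$. Apply Theorem \ref{B1} with the degrees in this order. Then $g_c=\Delta$, $g_{c+1}=\pi$, and $g_{k+2}=g_{k+1}g_k$ for $k\ge c$. Thus $g_{c+j}=\pi^{F_j}\Delta^{F_{j-1}}$ for $j\ge1$, and
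$$\reg I\le\Delta+\sigma+\sum_{j=1}^{d-1}\bigl(\pi^{F_j}\Delta^{F_{j-1}}-1\bigr).$$
This settles $d=2$. For $d=3$, since $\sigma\le\pi-1$, the right side is at most $\Delta+2\pi-3+\pi\Delta\le2\pi\Delta$. The bound for larger $d$ follows because $g_{k+1}\ge2g_k$ for $k>c$.

(i) Make the same computation with $s=1$ and $g_1=\Delta$, which gives $g_k=\Delta^{F_k}$.
\end{proof}

For $d=2$ our bound has order $\Delta^c$. The following example shows that this order is attained. Its cases $c=2,3$ show that the exponent in Theorem \ref{I1}(i) is optimal for $n=4,5$. It is a variant of the examples of Caviglia and of Chardin and Fall [CF].

\begin{Example}\label{B2} Let $c,N\ge2$, $E=N^{c-1}$, $D=(c-1)(N-1)+1$ and $R=K[x_1,\dots,x_{c-1},w,s,t]$. Give $x_i$ the weight $N^{i-1}$ and $w$ the weight $0$. The binomials $x_{i+1}w^{N-1}-x_i^N$, $1\le i\le c-2$, form a regular sequence together with $w$. So they generate the prime ideal of a monomial curve, which identifies the monomials in $x,w$ of equal degree and weight. In degree $D-1$ all the weights $0,\dots,E-1$ occur.

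Let $I$ be generated by these binomials, by $x_1s^N-wt^N$, by $(x,w)^{D+1}$, and by the monomials in $x,w$ of degree $D$ whose weight is $0$ or at least $E$. Then $d=2$ and $\Delta\le cN$. The part of $S$ of degree $D$ in $x,w$ is a direct summand over $K[s,t]$. It has generators $e_1,\dots,e_{E-1}$ and relations $s^Ne_{v+1}=t^Ne_v$ for $0\le v<E$, where $e_0=e_E=0$. The syzygies of these relations are generated by one element, with coefficients of degree $N(E-1)$. Hence $\reg I\ge D+NE-1\ge N^c$.
\end{Example}

The next construction follows the recursive scheme of [MM] and [Y]. Yap squares the degree at the cost of two variables, while we cube it at the cost of three.

\begin{Proposition}\label{B3} For each $k\ge0$ there is a constant $C$ with the following property. For all $N\ge2$ some homogeneous ideal in $3k+4$ variables is generated in degrees at most $N+C$ and has regularity at least $N^{3^k}$.
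\end{Proposition}

\begin{proof} Put $L=N^{3^k}$ and $z=(z_1,\dots,z_{3k})$. We first construct a system of linear equations without constant terms, in unknowns $u,v,\dots$, such that:
\begin{itemize}
\item[(a)] its size is bounded in terms of $k$, and its coefficients lie in $K[t,z]$ and have degree at most $N$;
\item[(b)] for every polynomial ring $Q$ over $K[t]$, a pair $(u,v)$ extends to a solution in $Q[z]$ if and only if $v\equiv t^Lu$ modulo $(z)$.
\end{itemize}
For $k=0$ take $v=t^Nu$. To pass from $k$ to $k+1$, consider over $Q'=Q[x,y,w]$ the equations
\begin{align*}
w^L(y^Lu-w^Lv')&=\alpha(x-t^Lw)+\beta(yw^L-x^Lw),\\
v-v'&=\gamma_1x+\gamma_2y+\gamma_3w.
\end{align*}
Modulo $x-t^Lw$ we have $yw^L-x^Lw=w^L(y-t^{L^2}w)$. So the first equation can be solved for $\alpha,\beta$ if and only if $y^Lu-w^Lv'$ lies in the prime $(x-t^Lw,\,y-t^{L^2}w)$. This means that $v'\equiv t^{L^3}u$ modulo that prime. Hence $(u,v)$ extends to a solution if and only if $v\equiv t^{L^3}u$ modulo $(x,y,w)$.

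With a bounded number of new unknowns, rewrite these equations as equations with coefficients of degree at most one, together with equations $v_i=s^Lu_i$ where $s\in\{t,x,y,w\}$. Read all of them as congruences modulo $(z)$ in $Q'[z]$. Express those of the first kind by adding unknown multiples of the $z_j$. Express those of the second kind by the system for $k$, with $s$ in place of $t$. The result is a system for $k+1$.

Let $\mu$ be the number of equations for $k$. Homogenize all coefficients to degree $N$, obtaining a matrix $\Phi$ over $P=K[t_0,t,z]$. Homogeneous generators of $\ker\Phi$ dehomogenize to generators of the module of solutions. One of these has $u\notin(z)$, and therefore $\deg v\ge L$. It follows that $\reg(\operatorname{coker}\Phi)\ge L+N-2$.

In $R=P[p,q]$ let $I$ be generated by $(p,q)^\mu$ and the forms $\sum_i\Phi_{ij}p^{i-1}q^{\mu-i}$. Their degrees are at most $N+\mu$. The $P$-module $R/I$ is finite and has $(\operatorname{coker}\Phi)(1-\mu)$ as a direct summand. Thus $\reg I\ge L$.
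\end{proof}

\section{Bounds for reduced rings}\label{C}

To prove Theorem \ref{I2} we realize $S$ as a quotient of two ideals generated in small degrees in only $d+1$ variables. Since $K$ is perfect, passing to its algebraic closure preserves reducedness and the arithmetic degree. So let $K$ be algebraically closed. We need a version, valid in every characteristic, of Vasconcelos' bound on reduction numbers [V, Section 9.3].

\begin{Lemma}\label{C1} Let $\pp$ be a homogeneous prime of degree $e$. Assume that $A=K[x_1,\dots,x_r]$ is a Noether normalization of $D=R/\pp$ and that $\Frac D$ is separable over $\Frac A$. Then $\mm^e\subseteq\pp+(x_1,\dots,x_r)$.
\end{Lemma}

\begin{proof} Let $\tau_1,\dots,\tau_e$ be the $A$-embeddings of $D$ in an algebraic closure $\Omega$ of $\Frac A$. Let $A'$ be the ring generated by their images. It is the quotient of $D\otimes_A\cdots\otimes_AD$ by a prime lying over $0$. Such a prime is minimal, hence homogeneous, so $A'$ is a finite graded extension of $A$.

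A regular ring containing a field is a direct summand of each of its finite extensions [Ho]. Thus there is an $A$-linear retraction $\lambda:A'\to A$, which we may take of degree zero. For any variables $x_{l_1},\dots,x_{l_e}$, the element
$$\prod_{i=1}^e\bigl(1\otimes x_{l_i}-\tau_i(x_{l_i})\otimes1\bigr)\in A'\otimes_AD$$
vanishes in $\Omega\otimes_AD=\Omega^e$. So it is $A$-torsion, and its image in $D$ under $\lambda\otimes1$ is zero. Expanding the product gives $x_{l_1}\cdots x_{l_e}\in(x_1,\dots,x_r)D$.
\end{proof}

\begin{Lemma}\label{C2} Let $S$ be reduced, with $d\ge1$ and $a=\adeg I\ge2$. In general coordinates there are homogeneous ideals $J_0\subseteq J$ of $R'=K[x_1,\dots,x_{d+1}]$ such that both are generated in degrees at most $3a$, both contain a nonzero form of degree $a$, and $J/J_0\cong S(2-2a)$ as $R'$-modules.
\end{Lemma}

\begin{proof} Let $\pp_j$ be the minimal primes of $I$, and let $D_j=R/\pp_j$ have dimension $d_j$ and degree $a_j$. In general coordinates $A_j=K[x_1,\dots,x_{d_j}]$ is a Noether normalization of $D_j$. Moreover, the extension of fraction fields is separable and generated by $x_{d_j+1}$. The minimal polynomial $f_j$ of $x_{d_j+1}$ is a form of degree $a_j$.

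We also have $f_j\notin\pp_i$ for $i\ne j$. Indeed, take a point of $V(\pp_i)\setminus V(\pp_j)$ in $\PP^{n-1}$. Its join with $V(\pp_j)$ has dimension at most $d_j$, so it misses the general center of projection $V(x_1,\dots,x_{d_j+1})$. Hence $f_j$ does not vanish at this point.

Let $C_j=A_j[x_{d_j+1}]/(f_j)\subseteq D_j$ and $f_j'=\partial f_j/\partial x_{d_j+1}$. Then $f_j'\notin\pp_j$. By the classical conductor formula [HS, Theorem 12.1.1], $f_j'$ multiplies the integral closure of $C_j$ into $C_j$. So multiplication by $f_j'$ defines a $C_j$-linear map $\theta_j:D_j\to C_j$.

Let $J_j\subseteq R'\cap\pp_j$ be generated by $f_j$ and the forms $f_j'x_l-\theta_j(x_l)$ for $d_j+1<l\le d+1$. All these have degree $a_j$, and $R'/J_j$ is a $C_j$-algebra. The map
$$\iota_j:D_j\to R'/J_j,\qquad \iota_j(s)=f_j'\theta_j(s),$$
is $R'$-linear, because $x_l\iota_j(s)=\theta_j(x_l)\theta_j(s)=f_j'\theta_j(x_ls)$.

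Put $v_j=\prod_{i\ne j}f_i$ and $J_0=\sum_jv_jJ_j$. This ideal is generated in degree $a$, contains $\prod_if_i$, and lies in $I$. Define
$$\iota:S\to R'/J_0,\qquad\iota(s)=\sum_jx_1^{a-a_j}v_j\,\iota_j(s).$$
The map $\iota$ is $R'$-linear and homogeneous of degree $2a-2$. Its composite with $R'/J_0\to D_j$ sends $s$ to $x_1^{a-a_j}v_j(f_j')^2s$. Since the multiplier is not in $\pp_j$, and $I=\bigcap\pp_j$, the map $\iota$ is injective. Write its image as $J/J_0$.

Multiplying the inclusions of Lemma \ref{C1} for all $\pp_j$ gives $\mm^a\subseteq I+(x_1,\dots,x_d)$. So $S$ is generated over $R'$ in degrees less than $a$, and $J$ is generated in degrees at most $3a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I2}] If $a=\adeg I=1$, then $I$ is linear. Otherwise apply Theorem \ref{B1} to $J$ and $J_0$, with $3a$ in place of $\Delta$, $s=1$ and $g_1=a$. Then $g_k=3^{F_{k-1}}a^{F_k}$. The regularity of $S$ is the same over $R$ and over $R'$, and $\reg J/J_0\le\max\{\reg J,\reg J_0\}$. Hence
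$$\reg I=\reg(J/J_0)-2a+3\le a+3+\sum_{k=1}^d(g_k-1).$$
For $d=3$ the right side is $3a^2+5a\le2g_3$. Since $g_{k+1}\ge2g_k$, it is at most $2g_d\le(3a)^{F_d}$ for all $d\ge3$.
\end{proof}

\section{Upper bounds for initial ideals}\label{D}

Following [HH] and [H], we use only the fact that $I$ and $\ini I$ have the same Hilbert function. The Hilbert polynomial of a nonempty projective scheme $X$ has a unique expression
$$P_X(t)=\sum_{i=1}^{b(X)}\binom{t+c_i-i+1}{c_i},\qquad c_1\ge\cdots\ge c_{b(X)}\ge0.$$
By Gotzmann's theorem [Go], the saturated ideal of $X$ is $b(X)$-regular. For $X=\operatorname{Proj}S$ one has, by [HH, Lemma 5],
\begin{equation}\label{ED1}
\reg(\ini I)\le\max\{\reg I,\ b(X)\}.
\end{equation}

We bound $b(X)$ directly, by hyperplane sections in the manner of Mumford and Kleiman, without estimating the Hilbert coefficients. For $t\ge0$ let $L_X(t)$ be the sum of the terms of $P_X(t)$ with $i\le t+1$. Write $u_+=\max\{u,0\}$. We say that an integer-valued function $h$ is {\it $G$-bounded on $X$} if
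$$b(X)\le G\quad\text{and}\quad h(t)-L_X(t)\le(G-1-t)_+\ \text{ for all }t\ge0.$$

\begin{Lemma}\label{D1} Let $Y\ne\emptyset$ be a general hyperplane section of $X$, and let $h'$ be $G$-bounded on $Y$. Assume that, for some integer $a'\ge0$, the function $h$ satisfies:
\begin{itemize}
\item[(a)] $h(t)\le a'+h'(0)+\cdots+h'(t)$ for $t\ge0$;
\item[(b)] for $t\ge G-1$, the function $h-P_X$ is nonnegative, decreases strictly until it reaches zero, and then stays zero.
\end{itemize}
Then $h$ is $G'$-bounded on $X$, where $G'=\binom{G+1}2+a'$.
\end{Lemma}

\begin{proof} Since $P_Y(t)=P_X(t)-P_X(t-1)$, the number $b(Y)$ counts the positive $c_i$. Also $L^+(t)=L_Y(0)+\cdots+L_Y(t)$ is the sum of the terms of $L_X(t)$ with $i\le b(Y)$. By (a),
$$h(t)-L_X(t)\le h(t)-L^+(t)\le a'+\tbinom G2=G'-G.$$
For $t\gg0$ the middle term is $b(X)-b(Y)$, so $b(X)\le G'$. The display also gives the required inequality for $t\le G-1$. For $t\ge G-1$ we have
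$$h(t)-L_X(t)=\bigl(h(t)-P_X(t)\bigr)+(b(X)-1-t)_+.$$
By (b) this decreases strictly until it vanishes, which gives the inequality for the remaining $t$.
\end{proof}

Define $G_1(m)=m$ and $G_{j+1}(m)=\binom{G_j(m)+1}2$ for $m\ge1$. From $G_{j+1}+1\le(G_j+1)^2/2$ we get $G_d(m)<2(\frac{m+1}2)^{2^{d-1}}$. So Theorem \ref{I3} follows from (\ref{ED1}) and the next result.

\begin{Theorem}\label{D2} Let $d\ge1$ and $X=\operatorname{Proj}S$. Both $\reg I$ and $b(X)$ are at most $G_d(\pi+\sigma+\Delta-1)$. If $S$ is reduced, both are at most $G_d(\adeg I)$.
\end{Theorem}

\begin{proof} After a purely transcendental extension, $K$ is infinite.

Put $m=\pi+\sigma+\Delta-1$. Consider all ideals of height $c$ that are generated in degrees at most $\Delta$ and contain a regular sequence of degrees $\delta_1,\dots,\delta_c$. We show by induction on $d$ that their Hilbert function $H_S$ is $G_d(m)$-bounded on $X$, and that $\reg I<G_d(m)$.

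Let $d=1$. Theorem \ref{B1} gives $\reg I\le\sigma+\Delta<m$. Further $H_S(t)\le\pi$, $b(X)=e\le\pi$ and $L_X(t)=\min\{e,t+1\}$. So $H_S(t)-L_X(t)$ is at most $\pi-1$ for $t<\sigma+\Delta$, and equals $(e-1-t)_+$ afterwards. Thus $H_S$ is $m$-bounded.

Let $d\ge2$, let $x$ be a general linear form, and put $G=G_{d-1}(m)>\Delta$. Condition (a) holds for $h=H_S$, $h'=H_{S/xS}$ and $a'=0$. By induction $\reg S/xS\le G-2$. Hence, for $t\ge G-1$, we have $H_S(t)-P_X(t)=\dim_KH^0_\mm(S)_t$, and $x:H^0_\mm(S)_t\to H^0_\mm(S)_{t+1}$ is surjective. If this map is also injective, then $(I:x)_t=I_t$. As $I$ is generated in degrees at most $t$ and $(I,x)$ is $t$-regular, the criterion [BS, Theorem 1.10] then shows that $I$ is $t$-regular, so $H^0_\mm(S)_t=0$. This proves (b). By Lemma \ref{D1}, $H_S$ is $G_d(m)$-bounded. In particular $H^0_\mm(S)_t=0$ for $t\ge G_d(m)-1$, whence $\reg I<G_d(m)$.

Now let $S$ be reduced and $a=\adeg I$. Since $I$ is saturated, it suffices to show that $h(t)=h^0(\mathcal O_X(t))$ is $G_d(a)$-bounded on $X$. For $d=1$ this holds because $h(t)=a=b(X)$.

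Let $d\ge2$, and let $a'$ be the total degree of the isolated points of $X$. A general hyperplane section $Y$ is reduced by Bertini's theorem [FOV, Corollary 3.4.14]. Its arithmetic degree is at most $a-a'$. So $h'(t)=h^0(\mathcal O_Y(t))$ is $G$-bounded on $Y$ for $G=G_{d-1}(a-a')$. A section of $\mathcal O_X(-1)$ vanishes on every component of positive dimension, so $h(-1)\le a'$. The sequences
$$0\to\mathcal O_X(t-1)\to\mathcal O_X(t)\to\mathcal O_Y(t)\to0$$
now give (a). Since the ideal of $Y$ is $G$-regular, they also show that $H^i(\mathcal O_X(t-1))\to H^i(\mathcal O_X(t))$ is injective for $i\ge1$ and $t\ge G-1$. By Serre vanishing, $h(t)=P_X(t)$ for $t\ge G-1$, which gives (b). Lemma \ref{D1} applies, and $G'=G_d(a-a')+a'\le G_d(a)$.
\end{proof}

\section{Lower bounds for initial ideals}\label{E}

In this section $K$ is infinite, the term order is lexicographic, and varieties are taken over $\overline K$. We project repeatedly from a point and pass to the double locus. Each step turns $E$ linear components into about $E^2/2$.

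For a nonzero homogeneous ideal $\fa$, let $D(\fa)$ be the largest degree of a minimal generator of $\ini\fa$. Let $V$ be a space of linear forms, $V'\subset V$ a hyperplane, and $x\in V\setminus V'$. The first two of Green's partial elimination ideals [Gr] of $\fa\subseteq K[V]$ are
\begin{align*}
K_0(\fa)&=\fa\cap K[V'],\\
K_1(\fa)&=\{\alpha\in K[V']:\ \alpha x+\beta\in\fa\text{ for some }\beta\in K[V']\}.
\end{align*}
They do not depend on the choice of $x$. If $x$ is the first variable and the others span $V'$, then the coefficient of $x^p$ in $\ini\fa$ is $\ini K_p(\fa)$ (see [CoS, Section 3]). Together with $\ini(h\fa)=\ini(h)\ini(\fa)$, this gives
\begin{equation}\label{EE1}
D(K_p(\fa))\le D(\fa)\le D(h\fa)
\end{equation}
for every form $h\ne0$, whenever $K_p(\fa)\ne0$.

Call a two-dimensional subspace $W\subseteq V$ a {\it simple component} of $\fa$ if $\fa$ and the prime $(W)$ agree after localization at $(W)$. Dividing $\fa$ by the greatest common divisor of its elements preserves all simple components.

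\begin{Lemma}\label{E1} Let $m=\dim V\ge4$, let $\fa\subset K[V]$ have height at least two, and let $V'$ be general. If $W_1,W_2$ are simple components of $\fa$ with $W_1\cap W_2=0$, then $(W_1\cap V')+(W_2\cap V')$ is a simple component of $K_1(\fa)$. Different unordered pairs give different components.
\end{Lemma}

\begin{proof} The space $V'$ consists of the linear forms vanishing at a general point $p\in\PP^{m-1}$, which lies outside $V(\fa)$. Write $W_i=\langle w_i,x-v_i\rangle$ with $w_i,v_i\in V'$. Put $\Lambda_i=V(W_i)$ and $\Pi=V(w_1,w_2)$. Since $W_1\cap W_2=0$, the forms $w_1,w_2$ are independent general members of the two pencils.

Let $Y\ne\Lambda_1,\Lambda_2$ be an associated subvariety of $\fa$. We claim that $\dim Y\cap\Pi\le m-5$. Outside $\Lambda_1\cup\Lambda_2$, this intersection is a general fiber of the map to $\PP^1\times\PP^1$ given by the pencils, and $\dim Y\le m-3$. On $\Lambda_1\setminus\Lambda_2$ it is a general fiber of a map to $\PP^1$, and $\dim Y\cap\Lambda_1\le m-4$. The same holds on $\Lambda_2\setminus\Lambda_1$. Finally $\dim\Lambda_1\cap\Lambda_2=m-5$, and the claim follows.

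Let $\qq=(w_1,w_2)\subset K[V']$. Then $V(\qq)\subset\PP^{m-2}$ has dimension $m-4$, and its preimage under the projection from $p$ is $\Pi\setminus\{p\}$. By the claim, $\Lambda_1$ and $\Lambda_2$ are the only associated subvarieties whose images contain $V(\qq)$. So $\qq$ determines the pair. For $O=K[V']_\qq$ we also get
$$\fa\,O[x]=(w_1,x-v_1)\cap(w_2,x-v_2).$$
An element $\alpha x+\beta$ lies in this ideal if and only if $\alpha v_i+\beta\in w_iO$ for $i=1,2$. Such a $\beta$ exists if and only if $\alpha(v_1-v_2)\in\qq O$. But $v_1-v_2\notin\qq$, since $W_1\cap W_2=0$. Hence $K_1(\fa)O=\qq O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I4}] Take general linear forms $\ell_{ik}$ for $1\le i\le c$ and $1\le k\le\delta_i$. In case (i), a {\it leaf} is any of the spaces $\langle\ell_{1k_1},\dots,\ell_{ck_c}\rangle$. In case (ii), put all $\delta_i=a$ and admit only the leaves with $k_1=\cdots=k_c$. Let $I$ be the intersection of the primes generated by the leaves. In case (i), the products $\prod_k\ell_{ik}$ define a generically reduced complete intersection, so they generate $I$.

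A {\it tree of depth} $0$ is a leaf. A tree of depth $j+1$ is an unordered pair of disjoint trees of depth $j$, where {\it disjoint} means that no $\ell_{ik}$ is used in both. Each tree of depth $d-1$ arises from exactly $2^{q-1}$ sequences of $q$ pairwise disjoint leaves. So the number $E$ of such trees is the lower bound stated in the theorem.

Given a flag $R_1=V_n\supset V_{n-1}\supset\cdots$, we attach to each tree $\tau$ of depth $j\le d-1$ a subspace $W_\tau\subseteq V_{d+2-j}$. For a leaf it is the intersection with $V_{d+2}$. For disjoint trees $\tau,\tau'$ of depth $j$ we put
$$W_{\{\tau,\tau'\}}=(W_\tau\cap V_{d+1-j})+(W_{\tau'}\cap V_{d+1-j}).$$
Call the flag {\it good} if all $W_\tau$ have dimension two and, in each depth $j\le d-2$, we have $W_\tau\not\subseteq V_{d+1-j}$ and $W_\tau\cap W_{\tau'}=0$ for disjoint $\tau,\tau'$. This is an open condition on the forms and the flag.

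A fixed flag is good for general forms. Indeed, by induction on $j$, the space $W_\tau$ is a general two-dimensional subspace of $V_{d+2-j}$, and it depends only on the forms used in $\tau$. So disjoint trees give independent general subspaces, and these meet in $0$ because $d+2-j\ge4$. Consequently, for our general forms, the good flags make up a dense open set. If we choose $V_{d+2},V_{d+1},\dots,V_2$ one after another, each general, then each partial flag extends to a good one.

For general $V_{d+2}$, the ideal $\fa_0=I\cap K[V_{d+2}]$ is the intersection of the distinct primes $(W_\tau)$, where $\tau$ runs over the leaves. Suppose that $j\le d-2$, that $\fa_j\subset K[V_{d+2-j}]$ has height two, and that the $W_\tau$ of depth $j$ are distinct simple components of $\fa_j$. Choose $V_{d+1-j}$ general, and let $\fa_{j+1}$ be $K_1(\fa_j)$ divided by the greatest common divisor of its elements. By Lemma \ref{E1}, $\fa_{j+1}$ has the same properties in depth $j+1$.

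We arrive at an ideal $\fa_{d-1}\subset K[V_3]$ that defines a finite subscheme of $\PP^2$ with at least $E$ points. For general $V_2$ these points have distinct images in $\PP^1$. So $K_0(\fa_{d-1})$ is nonzero, and all its nonzero forms have degree at least $E$. Choose coordinates such that each $V_m$ is spanned by the last $m$ variables. Repeated use of (\ref{EE1}) gives
$$D(I)\ge D(\fa_0)\ge\cdots\ge D(\fa_{d-1})\ge D(K_0(\fa_{d-1}))\ge E.\qedhere$$
\end{proof}

\section*{References}

\begin{itemize}
\item[{[AKS]}] J. Ahn, S. Kwak and Y. Song, {\it The degree complexity of smooth surfaces of codimension 2}, arXiv:1008.0978.

\item[{[BH]}] J. Backelin and J. Herzog, {\it On Ulrich-modules over hypersurface rings}, Commutative algebra (Berkeley, 1987), Springer, 1989, 63--68.

\item[{[BM]}] D. Bayer and D. Mumford, {\it What can be computed in algebraic geometry?}, Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ. Press, 1993, 1--48.

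\item[{[BS]}] D. Bayer and M. Stillman, {\it A criterion for detecting $m$-regularity}, Invent. Math. {\bf 87} (1987), 1--11.

\item[{[BE]}] D. Buchsbaum and D. Eisenbud, {\it Some structure theorems for finite free resolutions}, Adv. Math. {\bf 12} (1974), 84--139.

\item[{[CD]}] G. Caviglia and A. De Stefani, {\it Linearly presented modules and bounds on the Castelnuovo-Mumford regularity of ideals}, arXiv:2104.13129.

\item[{[CS]}] G. Caviglia and E. Sbarra, {\it Characteristic-free bounds for the Castelnuovo-Mumford regularity}, Compos. Math. {\bf 141} (2005), 1365--1373.

\item[{[CF]}] M. Chardin and A. L. Fall, {\it Sur la r\'egularit\'e de Castelnuovo-Mumford des id\'eaux, en dimension 2}, C. R. Math. Acad. Sci. Paris {\bf 341} (2005), 233--238.

\item[{[CFN]}] M. Chardin, A. L. Fall and U. Nagel, {\it Bounds for the Castelnuovo-Mumford regularity of modules}, Math. Z. {\bf 258} (2008), 69--80.

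\item[{[C]}] L. N. Childs, {\it Linearizing of $n$-ic forms and generalized Clifford algebras}, Linear and Multilinear Algebra {\bf 5} (1978), 267--278.

\item[{[CoS]}] A. Conca and J. Sidman, {\it Generic initial ideals of points and curves}, arXiv:math/0402418.

\item[{[D]}] T. W. Dub\'e, {\it The structure of polynomial ideals and Gr\"obner bases}, SIAM J. Comput. {\bf 19} (1990), 750--775.

\item[{[FOV]}] H. Flenner, L. O'Carroll and W. Vogel, Joins and intersections, Springer, 1999.

\item[{[Go]}] G. Gotzmann, {\it Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. {\bf 158} (1978), 61--70.

\item[{[Gr]}] M. Green, {\it Generic initial ideals}, Six lectures on commutative algebra, Birkh\"auser, 1998, 119--186.

\item[{[He]}] G. Hermann, {\it Die Frage der endlich vielen Schritte in der Theorie der Polynomideale}, Math. Ann. {\bf 95} (1926), 736--788.

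\item[{[H]}] L. T. Hoa, {\it Finiteness of Hilbert functions and bounds for Castelnuovo-Mumford regularity of initial ideals}, arXiv:math/0608118.

\item[{[HH]}] L. T. Hoa and E. Hyry, {\it Castelnuovo-Mumford regularity of initial ideals}, J. Symbolic Comput. {\bf 38} (2004), 1327--1341.

\item[{[Ho]}] M. Hochster, {\it Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. {\bf 51} (1973), 25--43.

\item[{[HS]}] C. Huneke and I. Swanson, Integral closure of ideals, rings, and modules, Cambridge Univ. Press, 2006.

\item[{[MM]}] E. W. Mayr and A. R. Meyer, {\it The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. {\bf 46} (1982), 305--329.

\item[{[MR]}] E. W. Mayr and S. Ritscher, {\it Dimension-dependent bounds for Gr\"obner bases of polynomial ideals}, J. Symbolic Comput. {\bf 49} (2013), 78--94.

\item[{[MP]}] J. McCullough and I. Peeva, {\it Counterexamples to the Eisenbud-Goto regularity conjecture}, J. Amer. Math. Soc. {\bf 31} (2018), 473--496.

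\item[{[O]}] OpenAI, {\it Commuting division-coefficient forms and the Artinian Eisenbud-Green-Harris conjecture}, preprint, 2026, github.com/openai/math.

\item[{[V]}] W. V. Vasconcelos, Computational methods in commutative algebra and algebraic geometry, Springer, 1998.

\item[{[Y]}] C. K. Yap, {\it A new lower bound construction for commutative Thue systems with applications}, J. Symbolic Comput. {\bf 12} (1991), 1--27.
\end{itemize}
\end{document}
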